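\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Oh}{\widehat\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vr}{\varrho}
\newcommand{\ls}{\lesssim}
\newcommand{\n}[1]{\lVert#1\rVert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pd}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\ez}{\mathbf e_2}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Sharp error estimates of a linear finite element scheme for nonlinear fluid--structure interactions with finite energy data}
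\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a two-dimensional Navier--Stokes fluid below an elastic beam that may deform largely, and its approximation by the linear monolithic finite element scheme of Schwarzacher, She and T\r{u}ma. We prove error estimates that assume neither smoothness of the exact solution nor its separation from the bottom. For all initial data with finite energy and positive height, the error of the velocity in $L^2L^2$ and of the interface in $L^\infty H^1$ is at most $C(\tau+h^2)^{1/3}$. The estimate holds on the whole time axis and requires no relation between the time step $\tau$ and the mesh size $h$. The constant depends on the data only through their energy norm and minimal height. For an undamped beam we prove a matching lower bound, so that $1/3$ is the exact exponent. With structural damping the estimate holds with every exponent below $1/2$ and with none above.
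\end{abstract}

\tableofcontents

\section{Introduction}
The interaction of a viscous fluid with an elastic wall is simulated routinely, for instance in hemodynamics. For a long time its error analysis was confined to linearized models on a fixed domain; see e.g.\ Buka\v{c} and Muha \cite{BM} and Burman et al.\ \cite{BDFG}. Schwarzacher, She and T\r{u}ma \cite{SST} removed this restriction. They proved the rate $\tau+h$ for a linear arbitrary Lagrangian--Eulerian (ALE) scheme for the Navier--Stokes equations below a moving beam. She, Tian and T\r{u}ma \cite{STT} extended this to a partitioned scheme. Bulk elastic solids were recently treated by Fern\'andez, Li and Olshanskii \cite{FLO} and by Li, Rao and Sun \cite{LRS}, with elements of degree at least three and two, respectively.

All these moving interface estimates are conditional. They postulate a smooth solution with non-degenerate geometry on a finite time interval, and their constants contain high Sobolev norms of that solution. For general data, the existence theory \cite{CDEG,Gra,MC,CGH} provides only weak solutions of finite energy. For these, compactness yields convergence of subsequences of time-discrete approximations \cite{MC}, but no rate. On a fixed domain, error analysis under realistic regularity goes back to Heywood and Rannacher \cite{HR}, and Li, Ma and Ueda \cite{LMU} reached $L^2$ data. We are not aware of such a result for a moving elastic boundary. The aim of this paper is to find the exact convergence rate of the scheme of \cite{SST} in the energy class.

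No uniform rate can hold in the energy norm (Remark~\ref{rem:norm}). We therefore measure the error one derivative lower and argue by duality. Three difficulties arise. First, the dual problem lives on a domain whose boundary has only energy regularity, and without damping it is not parabolic. We pose it on the \emph{computed} domain, keep only the beam frequencies up to $N$, and prove strong estimates that are uniform in $N$ and in time. Second, the dual velocity must be turned into a test function for two different domains. The correction for the exact domain has a time derivative that contains the error of the beam velocity, which is controlled only in $H^{-1/2}$. We exploit its divergence structure. Third, to avoid a relation between $\tau$ and $h$ we need a sharp bound for the discrete acceleration of the fluid.

The exponent $1/3$ has a simple meaning. A beam mode of wave number $n$ oscillates with frequency $n^2$, and the fluid needs a time of order at least $1/n$ to damp it. In this time the scheme accumulates the relative error $(\tau+h^2)n^3$. Hence the modes above $N=(\tau+h^2)^{-1/3}$ are lost, and they have size $1/N$ in our norm.

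\begin{tcolorbox}
The \emph{main result} is that, for all finite energy data of positive height, the scheme of \cite{SST} has the following properties.
\begin{itemize}
\item For small $\tau$ and $h$ it can be continued for all times, and the computed beam stays away from the bottom (Theorem~\ref{thm:main}).
\item It converges uniformly in time with the rate $(\tau+h^2)^{1/3}$. For a damped beam every exponent below $1/2$ is admissible (Theorem~\ref{thm:main}).
\item The exponents $1/3$ and $1/2$ cannot be increased (Theorem~\ref{thm:sharp}).
\end{itemize}
\end{tcolorbox}

Several tools are adapted from earlier work. The Fortin operator on a variable geometry and its combination with a Bogovskij correction are taken from \cite{SST}; for the comparison of solutions on different domains see also Schwarzacher and Sroczinski \cite{SS}. The gain of regularity of a structure from the viscosity of the fluid was used by Muha and Schwarzacher \cite{MS}. Absence of contact for strong solutions is due to Grandmont and Hillairet \cite{GH} for a damped beam and to Liu \cite{Liu} for an undamped one. As an auxiliary step we need it for weak solutions and uniformly in time. We obtain this by modifying the test function of \cite{GH}.

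\subsection{Problem formulation}
We choose units in which the period is $2\pi$ and the density and viscosity of the fluid equal one. Let $\Sigma=\mathbb R/2\pi\mathbb Z$ and $\Omega_\eta=\{(x,y):x\in\Sigma,\ 0<y<\eta(t,x)\}$.

\paragraph{Fluid model.} With $\mathbb T=\nabla u+\nabla u^T-p\mathbb I$, the velocity and pressure satisfy
\[
u_t+(u\cdot\nabla)u=\Div\mathbb T,\quad \Div u=0\quad\text{in }\Omega_\eta,\qquad u=0\quad\text{at }y=0 .
\]
\paragraph{Structure model.} Let $\vr,\gamma_2>0$, $\gamma_1,\gamma_3\ge0$ and $\Lambda=(-\pd_x^2)^{1/2}$. The height satisfies
\[
\vr\xi_t+B\eta+\gamma_3\Lambda^2\xi=f,\qquad \xi=\eta_t,\qquad B=\gamma_2\Lambda^4+\gamma_1\Lambda^2 .
\]
\paragraph{Coupling conditions.} At $y=\eta$ we require $u=\xi\ez$ and $f=-\ez\cdot\mathbb T(-\eta_x,1)^T$.

\medskip
The ALE map $(x,z)\mapsto(x,z\eta)$ sends $\Oh=\Sigma\times(0,1)$ to $\Omega_\eta$. We denote a velocity and its composition with this map by the same letter. On $\Oh$ and on $\Sigma$ we write $(\cdot,\cdot)$ and $\n\cdot$ for the $L^2$ product and norm, and $\n\cdot_s$ for the $H^s$ norm. Let $\cD_R$ be the set of initial data with $\eta_0>0$ and
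\[
\n{u_0}+\n{\xi_0}+\n{\eta_0}_2+\n{1/\eta_0}_{L^\infty}\le R,
\]
where $u_0$ is solenoidal in $\Omega_{\eta_0}$ and has the normal traces of $0$ at the bottom and of $\xi_0\ez$ at the top. The constants in $\ls$ may depend on $R$, $\vr$, $\gamma_i$, the regularity of the mesh, and the exponent $\beta$ of Section~\ref{sec:err}. They never depend on $\tau$, $h$ or time.

The \textbf{plan of the paper} is as follows. Section~2 introduces weak solutions and Section~3 the scheme. Section~4 contains the discrete energy bounds, and Section~5 the interpolation operators. We prove the error estimate in Section~6 and its optimality in Section~7, and conclude in Section~8. Three technical proofs are placed in the appendices.

\section{Weak formulation and stability}
\subsection{Notation on the reference domain}
Let $V=\{w\in H^1(\Oh)^2: w|_{z=0}=0,\ w_1|_{z=1}=0\}$ and $\tr w=w_2|_{z=1}$. Then $\n w_1+\n{\tr w}_{1/2}\ls\n{\nabla w}$ on $V$. For functions $\sigma>0$ and $e$ on $\Sigma$ we set
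\[
A_\sigma=\begin{pmatrix}\sigma&0\\-z\sigma_x&1\end{pmatrix},\quad
\dot A_e=\begin{pmatrix}e&0\\-ze_x&0\end{pmatrix},\quad
d_\sigma w=\Div(A_\sigma w)=\sigma\pd_xw_1-z\sigma_x\pd_zw_1+\pd_zw_2 .
\]
Thus $A_{\sigma+e}-A_\sigma=\dot A_e$, and $d_\sigma w=0$ means that $w$ is solenoidal in $\Omega_\sigma$. With $\nabla^\perp=(-\pd_z,\pd_x)$ we have, for $w\in V$ and $q\in H^1(\Oh)$,
\begin{align}
(q,d_\sigma w)&=(q|_{z=1},\tr w)-(\nabla q,A_\sigma w),\label{green}\\
(q,\Div(\dot A_ew))&=-(\nabla q,\dot A_ew)=-(\nabla q,ez\nabla^\perp w_1).\label{two}
\end{align}
The last expression contains no derivative of $e$, and the middle one no derivative of $w$. The viscous form is
\[
a_\sigma(v,w)=\int_{\Omega_\sigma}(\nabla v+\nabla v^T):\nabla w=\int_{\Oh}\mathbb C(z,\sigma,\sigma_x)\nabla v:\nabla w
\]
with a smooth tensor $\mathbb C$. On $V$ it equals $\int_{\Omega_\sigma}(\nabla v:\nabla w+\Div v\Div w)$, because $v_1$ and $w_1$ vanish on the boundary. It is therefore coercive, uniformly for bounded $\n\sigma_{W^{1,\infty}}+\n{1/\sigma}_{L^\infty}$.

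Let $X=H^1(\Sigma;L^2(0,1))$ and $\n f_*=\sup_x\n{f(x,\cdot)}_{L^2(0,1)}$. For $e=e(x)$ we have
\begin{equation}\label{aniso}
\n f_*^2\ls\n f\n f_X,\qquad \n{ef}\le\n e\n f_*,\qquad
|(ef,g)|^2\ls\n e_{-1/2}^2\n f\n f_X\n g\n g_X .
\end{equation}
For the last bound, write the $H^{1/2}$ norm in terms of differences. This shows that the $H^{1/2}$ norm of $\int_0^1fg\,dz$ is $\ls\n f_*\n g_{H^{1/2}(\Sigma;L^2)}+\n g_*\n f_{H^{1/2}(\Sigma;L^2)}$, and it remains to interpolate.

By \eqref{aniso}, functions in $H^1(\Sigma)$ are multipliers on $X$ and on $H^1(\Oh)$. Hence, if $\n\sigma_2+\n{1/\sigma}_{L^\infty}\ls1$, the matrices $A_\sigma^{\pm1}$ are bounded on $L^2$, $X$, $X'$ and $V$, and they preserve $\tr$. One integration by parts in $x$ gives
\begin{equation}\label{At}
|\langle(\pd_tA_\sigma^{\pm1})w,f\rangle|\ls\n{\sigma_t}\n w_X\n f_X .
\end{equation}

We use two solution operators of the unforced Stokes system in $\Oh$, both acting on data of mean zero. The field $\cB f\in H^1_0$ has divergence $f$. The field $L\psi\in V$ is solenoidal with $\tr L\psi=\psi$. Both operators commute with $\pd_x$. The standard energy bounds, and duality with the $H^2\times H^1$ regularity of the Stokes system, give
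\begin{equation}\label{stokes}
\n{\cB f}_1\ls\n f,\quad \n{\cB f}\ls\n f_{(H^1)'},\quad \n{L\psi}_1\ls\n\psi_{1/2},\quad\n{L\psi}\ls\n\psi_{-1/2}.
\end{equation}

\subsection{Weak solutions}
\begin{Definition}\label{def}
A weak solution on $[0,T_*)$, $T_*\le\infty$, consists of a continuous $\eta>0$ with $\eta(0)=\eta_0$, and of $u$ with $u(t)\in V$, $d_\eta u=0$ and $\tr u=\xi=\eta_t$ for a.e.\ $t$, such that the following hold.
\begin{enumerate}
\item The energy $E=\frac12[(\eta u,u)+\vr\n\xi^2+(B\eta,\eta)]$ satisfies $E(t)+\int_0^t(a_\eta(u,u)+\gamma_3\n{\xi_x}^2)\le E(0)$ for a.e.\ $t$.
\item With $b=A_\eta u-z\xi\ez$ and $\psi=\tr\Phi$, the identity
\begin{multline}\label{weak}
\frac d{dt}\big[(\eta u,\Phi)+\vr(\xi,\psi)\big]=\langle\Phi_t,\eta u\rangle+\vr(\xi,\psi_t)+((b\cdot\nabla)\Phi,u)\\-a_\eta(u,\Phi)-(B\eta+\gamma_3\Lambda^2\xi,\psi)
\end{multline}
holds in integrated form with the initial values $u_0,\xi_0$. Here $\Phi$ is any field which, in the Eulerian variables, is smooth, solenoidal, zero near the bottom and equal to $\psi(t,x)\ez$ near the beam.
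\end{enumerate}
\end{Definition}

For data in $\cD_R$ and $\gamma_3\ge0$ such a solution exists as long as $\min\eta$ does not tend to zero; see \cite{CDEG,Gra} and, for the periodic setting, \cite{CGH}.

\begin{Lemma}\label{lem:test}
Let $T<T_*$ and $\mathcal W=L^2(0,T;V)\cap H^1(0,T;X')$. Then \eqref{weak} holds for all $\Phi\in\mathcal W$ with $d_\eta\Phi=0$ and $\tr\Phi\in L^2H^2\cap H^1L^2$.
\end{Lemma}
\begin{proof}
We have $\mathcal W\subset C([0,T];L^2)$, and all terms of the integrated identity are continuous in the stated norms. By \eqref{At}, $W=A_\eta\Phi$ belongs to $\mathcal W$, and $\Div W=0$. We may mollify $W$ in $t$ and $x$. Subtracting $\nabla^\perp(\chi(z)\pd_x^{-1}\psi)$, with a cut-off $\chi$, leaves a solenoidal $H^1_0$ field. By density we may thus assume that $W$ is smooth, zero near $z=0$, and equal to $\psi\ez$ near and above $z=1$. If $\eta'$ is a fine mollification of $\eta$, then $(A_{\eta'}^{-1}W)(t,x,z\eta/\eta')$ is admissible in Definition~\ref{def}. These fields are bounded in $\mathcal W$ and converge weakly to $\Phi$.
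\end{proof}

\begin{Lemma}[Distance from the bottom]\label{lem:gap}
There is $c_0>0$, depending only on $R,\vr,\gamma_i$, such that $\eta\ge2c_0$ for every weak solution with data in $\cD_R$.
\end{Lemma}
The proof is given in Appendix~\ref{app:gap}. In particular, weak solutions exist on arbitrarily long intervals.

\section{Numerical method}
\subsection{Time and space discretization}
Let $t_k=k\tau$ and $D_tv^k=(v^k-v^{k-1})/\tau$. We take a shape regular, quasi-uniform periodic triangulation of $\Oh$ whose nodes on $z=1$ are equidistant with spacing $h$. Throughout,
\[
\eps=(\tau+h^2)^{1/2}
\]
is small. Let $V_h^f\subset V$ be the P1-bubble space, $Q_h^f$ the continuous P1 space, and $V_h^s=\tr V_h^f$. We set
\[
Z_h(\sigma)=\{w\in V_h^f:(q,d_\sigma w)=0\ \text{ for all }q\in Q^f_h\}.
\]
Taking $q=1$ shows that traces of such fields have mean zero. Let $P_h$ be the $L^2$ projection and $R_h$ the mean preserving Riesz projection onto $V_h^s$. On $V_h^s$ we define $\Lambda_h\ge0$ by $(\Lambda_h^2\chi,\psi)=(\chi_x,\psi_x)$, and $B_h=\gamma_2\Lambda_h^4+\gamma_1\Lambda_h^2$.

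\subsection{The numerical method}
We set $\eta_h^k=R_h\eta_0$ for $k\le0$. We define $u_h^0\in Z_h(\eta_h^0)$ and $\xi_h^0=\tr u_h^0$ by
\begin{equation}\label{init}
(\eta_h^0u_h^0,w)+\tau(\nabla u_h^0,\nabla w)+\vr(\xi_h^0,\tr w)=(\eta_0u_0,w)+\vr(\xi_0,\tr w)\quad\forall w\in Z_h(\eta_h^0).
\end{equation}
Further, let $m^k=\eta_h^{k-1}u_h^k$, $b^k=A_{\eta_h^{k-1}}u_h^{k-1}-zD_t\eta_h^{k-1}\ez$, and
\begin{align*}
c^k(w)&=\tfrac12((b^k\cdot\nabla)u_h^k,w)-\tfrac12((b^k\cdot\nabla)w,u_h^k)-\tfrac12(D_t\eta_h^{k-1}\,u_h^k,w),\\
\ell^k(w)&=(D_tm^k,w)+c^k(w)+a_{\eta_h^{k-1}}(u_h^k,w).
\end{align*}
\paragraph{Scheme-R.} For $k\ge1$ find $u_h^k\in Z_h(\eta_h^{k-1})$ and $p_h^k\in Q_h^f$ such that, with $\xi_h^k=\tr u_h^k$ and $\eta_h^k=\eta_h^{k-1}+\tau\xi_h^k$,
\begin{equation}\label{scheme}
\ell^k(w)-(p_h^k,d_{\eta_h^{k-1}}w)+(\vr D_t\xi_h^k+B_h\eta_h^k+\gamma_3\Lambda_h^2\xi_h^k,\tr w)=0\quad\forall w\in V_h^f .
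\end{equation}

\begin{Remark}
This is Scheme-R of \cite{SST} with periodic spaces; our $\eta_h^k$ is called $\eta_h^{k+1}$ there. Only the starting values differ, since they must make sense for $u_0,\xi_0\in L^2$.
\end{Remark}

\section{Stability}
Until the last step of the proof of Theorem~\ref{thm:main} we fix $K\ge1$ and assume
\begin{equation}\label{HK}
\eta_h^k\ge c_0\qquad\text{for }k\le K-1 .
\end{equation}
No constant will depend on $K$. The next result is the energy estimate of \cite{SST}.

\begin{Theorem}[Energy estimates]\label{thm:energy}
The steps $k=1,\dots,K$ are uniquely solvable. With $\kappa_k=\n{\nabla u_h^k}+\n{\nabla u_h^{k-1}}+\gamma_3\n{\xi_h^k}_1$,
\begin{equation}\label{energy}
\max_{0\le k\le K}\big(\n{u_h^k}+\n{\xi_h^k}+\n{\Lambda_h^2\eta_h^k}\big)+\sum_{k=1}^K\big(\tau\kappa_k^2+\n{u_h^k-u_h^{k-1}}^2+\n{\xi_h^k-\xi_h^{k-1}}^2\big)\ls1 .
\end{equation}
\end{Theorem}
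\begin{proof}
The mass coefficient of $u_h^k$ is $(\eta_h^{k-1}+\eta_h^{k-2})/(2\tau)>0$, so the problem is coercive on $Z_h(\eta_h^{k-1})$. Bubble test functions determine $\nabla p_h^k$, and a test function with $\int\tr w\neq0$ determines the remaining constant. Let $E^k=\frac12[(m^k,u_h^k)+\vr\n{\xi_h^k}^2+(B_h\eta_h^k,\eta_h^k)]$. Testing with $u_h^k$ gives
\[
D_tE^k+a_{\eta_h^{k-1}}(u_h^k,u_h^k)+\gamma_3\n{\pd_x\xi_h^k}^2+\frac\tau2\big[(\eta_h^{k-2}D_tu_h^k,D_tu_h^k)+\vr\n{D_t\xi_h^k}^2+(B_h\xi_h^k,\xi_h^k)\big]=0 .
\]
By \eqref{init} and $\Lambda_h^2R_h=P_h\Lambda^2$ we have $E^0+\tau\n{\nabla u_h^0}^2\ls1$. The mean of $\eta_h^k$ is conserved. Hence $\n{\eta_h^k}_{W^{1,\infty}}\ls1$ by \eqref{Jh} below, and the viscous forms are uniformly coercive.
\end{proof}

By \eqref{energy} and the inverse inequality, $\kappa_k\ls\min\{\tau^{-1/2},h^{-1}\}\ls1/\eps$. Ladyzhenskaya's inequality and $\n\psi_{L^4}^2\ls\n\psi\n\psi_{1/2}$ give $\n{b^k}_{L^4}+\n{u_h^k}_{L^4}\ls\kappa_k^{1/2}$. Consequently, for $w\in V$,
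\begin{equation}\label{conv}
|c^k(w)|\ls\kappa_k\n{\nabla w}+\kappa_k^2\n w\ls\kappa_k\tn w,\qquad \tn w:=\n{\nabla w}+\eps^{-1}\n w .
\end{equation}

\section{Interpolation operators}
\subsection{Interpolation of the solid deformation}
Let $J_h$ be the Fourier projection onto the wave numbers $|n|\le1/h$. Every $\chi\in V_h^s$ is the Riesz projection of a function $\chi^*$ with $\Lambda^2\chi^*=\Lambda_h^2\chi$. Up to a constant it is thus the nodal interpolant of $\chi^*$. Comparing $\chi$ and $J_h\chi$ with $\chi^*$, we get
\begin{equation}\label{Jh}
\n{\chi_x}_{L^\infty}+\n{\pd_x^2J_h\chi}+h^{-1}\n{\chi-J_h\chi}_1+h^{-2}\n{\chi-J_h\chi}\ls\n{\Lambda_h^2\chi}.
\end{equation}
On $(t_{k-1},t_k]$ we put $u_h=u_h^k$, $\xi_h=\xi_h^k$ and $\bar\eta=\eta_h^{k-1}$. Let $\eta_h$, $\wt m$, $\wt\xi$ be the piecewise linear interpolants of $\eta_h^k$, $m^k$, $\xi_h^k$. From now on
\[
\sigma=J_h\eta_h .
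\]
We have $\sigma_t=J_h\xi_h$ and $\n{\eta_h^k-\eta_h^{k-1}}\ls\tau$. Since $\n{\chi_x}^2\le\n\chi\n{\Lambda_h^2\chi}$, it follows on $[0,t_K]$ that
\begin{equation}\label{sigma}
\begin{gathered}
\n{\sigma-\bar\eta}+\eps\n{\sigma-\bar\eta}_1\ls\eps^2,\qquad\n{\sigma-\eta_h}_1\ls h,\qquad\sigma\ge c_0/2,\\
\n\sigma_2+\n{\sigma_t}+\n{\sigma_t}_{L^2L^2}\ls1 .
\end{gathered}
\end{equation}

Since the grid on $\Sigma$ is uniform, $P_he^{inx}$ is an eigenfunction of $\Lambda_h^2$. For $|n|\le1/h$ the eigenvalue is
\begin{equation}\label{symbol}
\lambda_n=\frac{6(1-\cos nh)}{h^2(2+\cos nh)}=n^2\Big(1+\frac{n^2h^2}{12}+O(n^4h^4)\Big).
\end{equation}
Let $\wt\Lambda^2$ and $\wt B$ be the Fourier multipliers with symbols $\lambda_n$ and $\gamma_2\lambda_n^2+\gamma_1\lambda_n$. For $\chi\in V_h^s$ and $\zeta=J_h\zeta$ we obtain
\begin{equation}\label{exact}
(\Lambda_h^2\chi,P_h\zeta)=(\chi,\wt\Lambda^2\zeta),\qquad(B_h\chi,P_h\zeta)=(\chi,\wt B\zeta).
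\end{equation}

\subsection{Interpolation of the fluid velocity}
Let $0\le k\le K$ and write $A^k=A_{\eta_h^{k-1}}$. For $f\in L^2(\Oh)^2$, let $\cK^kf$ be the combination of bubbles for which $A^k\cK^kf$ and $f$ have the same mean on each triangle. The local matrices are triangular with diagonal entries of size $h^2$. Therefore
\begin{equation}\label{bubble}
\n{\cK^kf}+h\n{\nabla\cK^kf}\ls\n f,\qquad\n{(D_t\cK^k)f}\ls\n{D_t\eta_h^{k-1}}_{W^{1,\infty}}\n f .
\end{equation}
Suppose that $v\in V_h^f$, and that $W\in L^2$ satisfies $(W,\nabla q)=(\tr v,q|_{z=1})$ for all $q\in Q_h^f$. As $\nabla q$ is piecewise constant, \eqref{green} yields
\begin{equation}\label{fortin}
v+\cK^k(W-A^kv)\in Z_h(\eta_h^{k-1}).
\end{equation}

\begin{Theorem}\label{thm:Pi}
Let $1\le k\le K$, $t\in[t_{k-1},t_k]$, and $\vp\in V$ with $d_{\sigma(t)}\vp=0$. Then there is $\Pi\vp\in Z_h(\eta_h^{k-1})$ with
\[
\tr\Pi\vp=P_h\tr\vp,\qquad\tn{\vp-\Pi\vp}\ls\eps^{j-1}\n\vp_j,\quad j=1,2 .
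\]
\end{Theorem}
\begin{proof}
Let $I_hw$ be the Scott--Zhang interpolant \cite{SZ} of $w\in V$, with its nodal values on $z=1$ replaced by those of $(P_h\tr w)\ez$. The replacement changes the trace by $O(h^{j-1/2}\n w_j)$ in $L^2(\Sigma)$. Hence $\n{w-I_hw}+h\n{w-I_hw}_1\ls h^j\n w_j$.

Write $M=\eps^{j-1}\n\vp_j$, $\bar\eta=\eta_h^{k-1}$, $e=\bar\eta-\sigma(t)$ and $f=d_{\bar\eta}\vp=\Div(\dot A_e\vp)$. By the last form in \eqref{two},
\[
\n f+\eps^{-1}\n f_{(H^1)'}\ls\big\|(|e_x|+\eps^{-1}|e|)\nabla\vp\big\|\ls M .
\]
For $j=2$ this follows from \eqref{aniso} and \eqref{sigma}. For $j=1$ the weight is bounded. So $r=A_{J_h\bar\eta}^{-1}\cB f$ satisfies $\tn r\ls M$.

Define $\Pi\vp$ by \eqref{fortin} with $v=I_h(\vp-r)$ and $W=A^k\vp-\cB f$. We have
\[
W-A^kv=A^k(\vp-r-v)+\dot A_{\bar\eta-J_h\bar\eta}\,r ,
\]
and by \eqref{Jh} this has norm $\ls hM$. The claim follows from \eqref{bubble} and $h\le\eps$.
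\end{proof}

\subsection{The discrete acceleration}
\begin{Lemma}\label{lem:acc}
We have $\sum_{k=1}^K\tau\n{D_tm^k}^2\ls\eps^{-2}$.
\end{Lemma}
\begin{proof}
Since $D_tm^k-\eta_h^{k-2}D_tu_h^k=D_t\eta_h^{k-1}u_h^k$ has norm $\ls\kappa_k$, the bound $\tau^{-1}$ follows from \eqref{energy}. It remains to prove the bound $h^{-2}$.

Put $|\psi|_s=\n{\Lambda_h^s\psi}$, where $\psi$ has mean zero if $s<0$. The $H^1$ stability of $P_h$ gives $|\psi|_{1/2}\ls\n\psi_{1/2}$ and $\n\psi_{-1/2}\ls|\psi|_{-1/2}$. Let $\Xi^k=B_h\eta_h^k+\gamma_3\Lambda_h^2\xi_h^k$. By \eqref{scheme}, \eqref{conv} and the inverse inequality,
\begin{equation}\label{acc1}
|(D_tm^k,w)+(\vr D_t\xi_h^k+\Xi^k,\tr w)|\ls h^{-1}\kappa_k\n w\qquad\forall w\in Z_h(\eta_h^{k-1}).
\end{equation}
For $\psi\in V_h^s$ of mean zero, define $L^k\psi$ by \eqref{fortin}, where $W=L\psi$ and $v$ is the P1 field with trace $\psi$ that vanishes at all other nodes. By \eqref{stokes} and \eqref{bubble},
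\[
\n{L^k\psi}\ls|\psi|_{-1/2},\qquad\n{(D_tL^k)\psi}\ls h^{-3/2}\kappa_k|\psi|_{-1/2}.
\]

First take $w^k=L^k\Lambda_h^3\eta_h^k$ in \eqref{acc1}, and sum both inertial terms by parts in $k$. The boundary terms are $O(h^{-1})$. Moreover,
\[
\n{w^k}\ls|\eta_h^k|_{7/2},\qquad\n{D_tw^k}\ls h^{-2}\kappa_k,\qquad\n{m^{k-1}}\ls\kappa_k,\qquad|\xi_h^k|_{3/2}+|\xi_h^{k-1}|_{3/2}\ls h^{-1}\kappa_k .
\]
We obtain $\sum\tau|\eta_h^k|_{7/2}^2\ls h^{-2}+\sum\tau h^{-1}\kappa_k|\eta_h^k|_{7/2}$. Therefore $\sum\tau|\Xi^k|_{-1/2}^2\ls h^{-2}$.

Next take
\[
w=D_tu_h^k+\cK^k\big((D_tA^k)u_h^{k-1}\big)+\vr^{-1}L^k\Xi^k .
\]
Subtracting the constraints for $u_h^k$ and $u_h^{k-1}$ shows that $w\in Z_h(\eta_h^{k-1})$. For this choice the beam term in \eqref{acc1} equals $\vr\n{\tr w}^2\ge0$. Furthermore $\n{(D_tA^k)u_h^{k-1}}\ls\n{D_t\eta_h^{k-1}}_1\n{u_h^{k-1}}_*\ls h^{-1}\kappa_k$. Hence $\n{D_tu_h^k}\ls h^{-1}\kappa_k+|\Xi^k|_{-1/2}$, which completes the proof.
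\end{proof}

\section{Error estimates}\label{sec:err}
If $\gamma_3=0$ we set $\beta=\frac13$ and $\nu=\frac12$. If $\gamma_3>0$ we fix any $\beta\in[\frac13,\frac12)$ and set $\nu=1$. In both cases
\begin{equation}\label{param}
\delta=(\tau+h^2)^\beta,\quad N=1/\delta\qquad\text{satisfy}\qquad\eps\le\delta,\quad\eps^2N^{3-2\nu}+\eps N^{1-\nu}\le2\delta .
\end{equation}
Given a weak solution, we define on $(t_{k-1},t_k]$
\[
\kappa(t)=\n{\nabla u(t)}+\kappa_k+\eps\n{D_tm^k}+\eps^{-1}\n{\xi_h^k-\xi_h^{k-1}} .
\]
The two energy bounds, \eqref{conv} and Lemma~\ref{lem:acc} give, up to the time $\min\{t_K,T_*\}$,
\begin{equation}\label{kappa}
\int\kappa^2\,dt\ls1,\qquad|\ell^k(w)|\ls\kappa\,\tn w,\qquad\n{\xi_h}_\nu\ls\kappa .
\end{equation}

\subsection{The dual problem}
Let $\cT_N$ be the space of real trigonometric polynomials of degree at most $N$ and mean zero.

\begin{Lemma}\label{lem:dual}
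Let $0<T\le t_K$, $\theta_T\in\cT_N$ and $\n g_{L^2(0,T;L^2)}+\n{\theta_T}_3\le1$. Then there are $\vp(t)\in V$, $q(t)\in H^1(\Oh)$, $\theta(t)\in\cT_N$ and $s(t)\perp\cT_N$ with
\[
d_\sigma\vp=0,\qquad\zeta:=\tr\vp=\theta_t,\qquad\vp(T)=0,\qquad\theta(T)=\theta_T,
\]
such that for all $w\in V$ and a.e.\ $t$
\begin{equation}\label{dual}
(\sigma\vp_t,w)-a_\sigma(\vp,w)+(q,d_\sigma w)+(\vr\zeta_t+B\theta-\gamma_3\Lambda^2\zeta+s,\tr w)=-(g,w).
\end{equation}
With $Y=\n\vp_2+\n q_1+\n{\vp_t}+\n s_{1/2}+\n\theta_{3+\nu}+\n\zeta_{1+\nu}+\n{\zeta_t}_{\nu-1}$ we have
\begin{equation}\label{dualest}
\sup_{[0,T]}\big(\n\vp_1+\n\zeta_1+\n\theta_3\big)+\n Y_{L^2(0,T)}\ls1 .
\end{equation}
\end{Lemma}
The proof is given in Appendix~\ref{app:dual}.

\subsection{Main result}
\begin{tcolorbox}
\begin{Theorem}[Convergence rate]\label{thm:main}
For every $R$ there are $\eps_0,C>0$ with the following property. Let the data belong to $\cD_R$ and let $\tau+h^2\le\eps_0^2$. Then Scheme-R is uniquely solvable for all $k\ge1$, and $\eta_h^k\ge c_0$. Every weak solution on $[0,T_*)$, $T_*\le\infty$, satisfies
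\[
\n{u_h-u}_{L^2(0,T_*;L^2)}+\n{\xi_h-\xi}_{L^2(0,T_*;H^{-1/2})}+\n{\eta_h-\eta}_{L^\infty(0,T_*;H^1)}\le C(\tau+h^2)^\beta .
\]
The constants depend only on $R$, $\vr$, $\gamma_i$, $\beta$ and the regularity of the mesh.
\end{Theorem}
\end{tcolorbox}
In particular, all weak solutions with the same data are restrictions of one solution on $[0,\infty)$, and the estimate holds with $T_*=\infty$.

\begin{proof}
We assume \eqref{HK} and consider times $T\le t_K$ with $T<T_*$. Let
\[
e=\eta-\sigma,\qquad e_u=u_h-u,\qquad\mathcal E(T)=\sup_{t\le T}\n{e(t)}_1+\n{e_u}_{L^2(0,T;L^2)} .
\]
The function $e$ has mean zero, $\n e_2\ls1$, and $\n{e(0)}_1\ls h$. Since $d_{\bar\eta}u_h\perp Q_h^f$, we have $|(q,d_{\bar\eta}u_h)|\ls h\kappa\n q_1$ for all $q\in H^1$. Subtracting \eqref{green} for $u_h$ and for $u$, we find
\begin{equation}\label{trace}
\n{\xi_h-\xi}_{-1/2}\ls\n{A_{\bar\eta}u_h-A_\eta u}+h\kappa\ls\n{e_u}+\n{\bar\eta-\eta}_1\n u_*+h\kappa .
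\end{equation}

\emph{Step 1: the error equation.} Take the solution from Lemma~\ref{lem:dual} and put
\[
r=A_\eta^{-1}\cB\Div(\dot A_e\vp).
\]
Then $d_\eta(\vp-r)=0$ and $\tr r=0$. We check in Appendix~\ref{app:res} that $r\in\mathcal W$. Define $b_h=A_{\bar\eta}u_h-z\xi_h\ez$ and
\[
G=\big[(\wt m,\vp)+\vr(\wt\xi,\zeta)+(\eta_h,\wt B\theta)\big]-\big[(\eta u,\vp-r)+\vr(\xi,\zeta)+(\eta,B\theta)\big].
\]
For $t\in(t_{k-1},t_k)$ we test \eqref{scheme} with $\Pi\vp(t)$ and use \eqref{exact}. We test \eqref{weak} with $\vp-r$, and \eqref{dual} with $e_u$. Together these identities give
\begin{equation}\label{erreq}
G'+(g,e_u)=\sum_{i=1}^7R_i ,
\end{equation}
where
\begin{align*}
R_1&=\ell^k(\vp-\Pi\vp),\\
R_2&=(\wt m-\sigma u_h,\vp_t)+(a_\sigma-a_{\bar\eta})(u_h,\vp)-(q,d_\sigma u_h),\\
R_3&=(\eta_h-\eta_h^k,\wt B\zeta)+\big(\xi_h,(\wt B-B)\theta-\gamma_3(\wt\Lambda^2-\Lambda^2)\zeta\big)+\vr(\wt\xi-\xi_h,\zeta_t)-(s,\xi_h-\xi),\\
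R_4&=-c^k(\vp)-((b_h\cdot\nabla)\vp,u_h),\\
R_5&=-(eu,\vp_t)+(a_\eta-a_\sigma)(u,\vp)+(q,d_\sigma u),\\
R_6&=\langle r_t,\eta u\rangle+((b\cdot\nabla)r,u)-a_\eta(u,r),\\
R_7&=((b_h\cdot\nabla)\vp,u_h)-((b\cdot\nabla)\vp,u).
\end{align*}
Neither the exact nor the discrete pressure appears. In Appendix~\ref{app:res} we prove
\begin{equation}\label{res}
\sum_{i=1}^7\int_0^T|R_i|\ls\delta+\Big(\int_0^T\kappa^2\n e_1^2\Big)^{1/2}+\Big(\int_0^T\kappa^{2/3}\n{e_u}^{4/3}\Big)^{3/4}=:\mathcal R(T).
\end{equation}

\emph{Step 2: the end points.} Since $N\le1/h$,
\[
(\eta_h,\wt B\theta)-(\eta,B\theta)=-(e,B\theta)+(\sigma,(\wt B-B)\theta).
\]
By \eqref{symbol} the last term is $\ls h^2\n\theta_4\ls h^2N\le\delta$. Hence $G(T)=-(e(T),B\theta_T)+O(\delta)$. At $t=0$ we have $|(e,B\theta)|+\n r\ls\n e_1\ls h$, by \eqref{two} and \eqref{stokes}. By \eqref{init} with $w=\Pi\vp(0)$, the remaining part of $G(0)$ equals
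\[
(\eta_h^0u_h^0-\eta_0u_0,\vp-\Pi\vp)+\vr(\xi_h^0-\xi_0,\zeta-P_h\zeta)-\tau(\nabla u_h^0,\nabla\Pi\vp).
\]
This is $O(\eps)$ by Theorem~\ref{thm:Pi} with $j=1$. Integrating \eqref{erreq} we arrive at
\[
\Big|\int_0^T(g,e_u)-(e(T),B\theta_T)\Big|\ls\mathcal R(T).
\]
We take the supremum over $g$ and $\theta_T$. The wave numbers above $N$ contribute at most $C\n e_2/N\ls\delta$ to $\n{e(T)}_1$. As $\mathcal R$ is increasing, we conclude that $\mathcal E(T)\ls\mathcal R(T)$.

\emph{Step 3: a Gr\"onwall argument.} Let $\lambda\in(0,1)$. By \eqref{kappa} we can split $[0,T]$ into at most $C/\lambda$ intervals $[T_{j-1},T_j]$ on which $\int\kappa^2\le\lambda$. H\"older's inequality gives
\[
\mathcal E(T_j)\le C\delta+C\mathcal E(T_{j-1})+C\lambda^{1/4}\mathcal E(T_j).
\]
We fix $\lambda$ with $C\lambda^{1/4}\le\frac12$ and iterate. This yields $\mathcal E(T)\ls\delta$. With \eqref{sigma} and \eqref{trace}, the asserted estimate follows up to the time $\min\{t_K,T_*\}$.

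\emph{Step 4: removal of \eqref{HK}.} For $K=1$ and small $h$, \eqref{HK} holds because $\eta_0\ge2c_0$. Suppose that it holds for some $K$. We apply the estimate to a weak solution with $T_*>t_K$. By Lemma~\ref{lem:gap}, $\eta_h^K\ge2c_0-C\delta$ with $C$ independent of $K$. If $\eps_0$ is small, then \eqref{HK} holds for $K+1$. Induction completes the proof.
\end{proof}

\section{Optimality of the convergence rate}
In this section the norms in time are taken over $(0,\infty)$.
\begin{tcolorbox}
\begin{Theorem}[Lower bounds]\label{thm:sharp}
There is $c>0$ such that the following hold for all sufficiently small $\tau$ and $h$.
\begin{enumerate}
\item If $\gamma_3=0$, there are data in $\cD_{10}$ with
\[
\min\big\{\n{u_h-u}_{L^2L^2},\ \n{\eta_h-\eta}_{L^\infty H^1}\big\}\ge c(\tau+h^2)^{1/3}.
\]
\item For every $\gamma_3\ge0$ there are data in $\cD_{10}$ with $\n{u_h-u}_{L^2L^2}\ge c(\tau+h^2)^{1/2}$.
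\end{enumerate}
Moreover, let $\gamma_3=0$, $(\tau_j,h_j)\to0$ and $0<\alpha_j\to0$. Then there is a single datum for which neither error in 1.\ is $O(\alpha_j(\tau_j+h_j^2)^{1/3})$.
\end{Theorem}
\end{tcolorbox}

\begin{proof}
Let $\gamma_3=0$, $a\in(0,1]$ and $n=\lceil M/\delta\rceil$, where $M\ge2$ will depend on $a$. Consider any datum in $\cD_{10}$ with $u_0=0$, $\xi_0=0$ and $(\eta_0,\cos nx)=\pi an^{-2}$. We show that both errors are at least $c(a)\delta$ for small $\eps$. Below, $o(1)$ refers to $\eps\to0$ with $M$ fixed, and is uniform in the datum. Note that $nh\to0$ and $\tau n^2\to0$.

\emph{The exact mode.} Let $W=L\cos nx=\pd_xL(n^{-1}\sin nx)$. By \eqref{stokes},
\[
\n W_1\ls n^{1/2},\qquad\n W\ls n^{-1/2},\qquad\n W_{X'}\ls n^{-3/2}.
\]
Put $\vr\omega^2=\gamma_2n^4+\gamma_1n^2$ and $\mu=(\eta u,A_\eta^{-1}W)/\vr$. Then $|\mu|\ls\min\{n^{-1/2},n^{-3/2}\kappa\}$. Consider
\[
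Z=\omega(\eta,\cos nx)+i\big[(\xi,\cos nx)+\mu\big].
\]
We test \eqref{weak} with $A_\eta^{-1}W$. By \eqref{At}, the three fluid terms on its right-hand side are $\ls n^{1/2}\kappa$, and so is $\omega\mu$. Thus $|Z'+i\omega Z|\ls n^{1/2}\kappa$.

\emph{The discrete mode.} Put $\vr\omega_h^2=\gamma_2\lambda_n^2+\gamma_1\lambda_n$, $\vp^k=A_{\sigma(t_k)}^{-1}W$ and $\mu^k=(m^k,\vp^k)/\vr$. The number $\mu^k$ obeys the same bounds as $\mu$. Let
\[
Z^k=\omega_h(\eta_h^k,\cos nx)+i\big[(\xi_h^k,\cos nx)+\mu^k\big].
\]
We test \eqref{scheme} with $\Pi\vp^k$. By Theorem~\ref{thm:Pi} with $j=1$, \eqref{kappa} and \eqref{At}, both $\ell^k(\vp^k-\Pi\vp^k)$ and $(m^{k-1},D_t\vp^k)$ are $\ls n^{1/2}\kappa$. With \eqref{conv} and \eqref{exact} we get $|D_tZ^k+i\omega_hZ^k|\ls n^{1/2}\kappa+n^{-1/2}\kappa^2$. Duhamel's formula yields, for $t\le t_k$,
\begin{equation}\label{modes}
|Z(t)-Z(0)e^{-i\omega t}|+|Z^k-Z^0(1+i\tau\omega_h)^{-k}|\ls(nt_k)^{1/2}+n^{-1/2}.
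\end{equation}
Here $Z(0)$ is comparable to $a$, and $Z^0=Z(0)+O(n^2h^2)$.

\emph{Comparison.} Define $\Gamma$ by $\tau(i\omega+\Gamma)=\log(1+i\tau\omega_h)$. By \eqref{symbol},
\[
\Gamma=\Big(\frac{\tau\omega^2}2+i\,\frac{\omega n^2h^2}{12}\Big)(1+o(1)).
\]
Hence $t_*=1/|\Gamma|$ is comparable to $\eps^{-2}n^{-4}$, that is, to $M^{-3}n^{-1}$. For $t\in[t_*/2,t_*]\cap(t_{k-1},t_k]$, \eqref{modes} gives
\[
Z(t)-Z^k=Z(0)e^{-i\omega t}(1-e^{-\Gamma t})+O(M^{-3/2})+o(1).
\]
For $|w|\le1$ we have $|1-e^{-w}|\ge|w|/4$, so $|1-e^{-\Gamma t}|\ge1/8$. Moreover $\omega t_*\to\infty$. Thus the real and the imaginary part of the leading term both have root mean square $\gtrsim a$ on $[t_*/2,t_*]$. We fix $M$ so large that the same is true for $Z(t)-Z^k$.

The real part is $\omega(\eta-\eta_h,\cos nx)+o(1)$. Therefore $\n{\eta_h-\eta}_{L^\infty H^1}\gtrsim a/n\ge c(a)\delta$. The imaginary part is $(\xi-\xi_h,\cos nx)+o(1)$. Therefore
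\[
\n{\xi_h-\xi}_{L^2(0,t_*;H^{-1/2})}\gtrsim a(t_*/n)^{1/2}\ge c(a)\delta .
\]
By \eqref{trace}, Theorem~\ref{thm:main} and $\n u_*^2\ls\kappa$, the left-hand side is $\ls\n{e_u}_{L^2L^2}+\delta t_*^{1/4}+h$. The last two terms are $o(\delta)$, which proves the bound for the velocity.

The choice $\eta_0=1+n^{-2}\cos nx$ gives 1. For the last assertion, pick for each $l\ge1$ an index $j_l$ so large that the above applies with $a=2^{-l}$, that $\alpha_{j_l}\le c(2^{-l})/l$, and that the corresponding wave numbers $n_l$ increase. Then take $\eta_0=1+\sum_l2^{-l}n_l^{-2}\cos n_lx$.

For 2.\ we use the exact solution $\eta=1$, $u=(e^{-n^2\pi^2t}\sin n\pi z,0)$. If $\tau\ge h^2$, take $n=\lceil\tau^{-1/2}\rceil$. The distance of $u$ in $L^2(0,\tau;L^2)$ from the functions that are constant in time is then $\gtrsim\tau^{1/2}$. If $\tau<h^2$, take $n=\lceil M/h\rceil$. For large $M$, the Riemann--Lebesgue lemma shows that on each triangle the projection of $\sin n\pi z$ onto cubic polynomials carries at most half of its norm. The error is then $\gtrsim1/n$.
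\end{proof}

\begin{Remark}\label{rem:norm}
For the data in 1., the proof also gives $\n{\xi_h-\xi}_{L^\infty L^2}\ge c$. Thus the error in the energy norm used in \cite{SST} does not tend to zero uniformly on $\cD_{10}$.
\end{Remark}

\section{Conclusion}
We have determined the convergence rate of a fully discrete scheme for a nonlinear fluid--structure interaction in the energy class. For the undamped beam, the worst error over $\cD_R$, $R\ge10$, is bounded above and below by multiples of $(\tau+h^2)^{1/3}$, uniformly in time. The limitation comes from the numerical damping and dispersion of the beam. The convection and the motion of the domain do not lower the exponent.

The analysis covers the unforced periodic problem in two dimensions, with a uniform grid on the interface. In three dimensions the energy does not bound the slope of the plate, and our argument does not apply. For the damped beam we have not decided whether the exponent $1/2$ itself is attained.

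\appendix
\section{Appendix: Proof of Lemma~\ref{lem:dual}}\label{app:dual}
We reverse time and change the sign of $\theta$. With $\Theta=B\theta+\gamma_3\Lambda^2\zeta$ the problem becomes
\begin{equation}\label{fwd}
(\sigma\vp_t,w)+a_\sigma(\vp,w)-(q,d_\sigma w)+(\vr\zeta_t+\Theta-s,\tr w)=(g,w),\qquad\theta_t=\zeta,
\end{equation}
with $\vp(0)=0$ and $\n{\theta(0)}_3\le1$.

\emph{Existence.} The field $v=A_\sigma\vp$ ranges over the fixed space $\{v\in V:\Div v=0,\ \tr v\in\cT_N\}$. The beam is finite dimensional, and $\sigma$ is smooth in $x$ and Lipschitz in $t$. The Galerkin method, with the test functions $v$ and $v_t$, gives $\vp\in H^1L^2\cap L^\infty V$ and $\zeta\in H^1(0,T;\cT_N)$. Stokes regularity in the smooth domains $\Omega_\sigma$ gives $\vp\in L^2H^2$ and $q\in L^2H^1$; we normalize $\int q=0$. With $\mathbb S=\mathbb C\nabla\vp-qA_\sigma^T$, \eqref{fwd} then holds for all $w\in V$, and
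\begin{equation}\label{strong}
\sigma\vp_t-\Div\mathbb S=g,\qquad s=\vr\zeta_t+\Theta+\mathbb S_{22}|_{z=1}\perp\cT_N .
\end{equation}

The following estimates use only \eqref{sigma}. Put $Y_0=\n\vp_2+\n q_1+\n{\vp_t}+\n g$ and $\mathcal Z=1+\n{Y_0}_{L^2(0,T)}<\infty$. By \eqref{aniso}, $\n s_{1/2}\ls\n{\mathbb S}_1\ls Y_0$.

\emph{Step 1: energy.} We test with $\vp$. Since $|(\sigma_t\vp,\vp)|\ls\n{\sigma_t}\n\vp\n{\nabla\vp}$ and $\int\n{\sigma_t}^2\ls1$, Gr\"onwall's lemma gives
\[
\sup\n\vp^2+\int\n{\nabla\vp}^2\ls1,\qquad\text{hence}\qquad\int\n{\nabla\vp}_*^2\ls\mathcal Z .
\]

\emph{Step 2: tangential derivatives.} We test with $-\vp_{xx}$, which is justified by difference quotients. Let $a'$ be the form with the coefficients $\frac d{dx}\mathbb C$. By \eqref{aniso}, $|a'(\vp,w)|\ls\n{\nabla\vp}_*\n{\nabla w}$. We obtain the energy balance for $(\vp_x,\zeta_x,\theta_x)$ with the source $(g,\vp_{xx})$ and the commutators
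\[
(\sigma_x\vp_t,\vp_x),\quad(\sigma_t\vp_x,\vp_x),\quad a'(\vp,\vp_x),\quad(q_x,\Div(\dot A_{\sigma_x}\vp))+(\nabla q,\dot A_{\sigma_x}\vp_x).
\]
The last one is $(q,d_\sigma\vp_{xx})$, rewritten with $d_\sigma\vp=0$ and \eqref{two}. Each commutator is $\ls Y_0\n{\nabla\vp}_*$. Thus
\begin{equation}\label{tang}
\sup\big(\n\zeta_1^2+\n\theta_3^2\big)+\int\big(\n{\nabla\vp_x}^2+\n\zeta_{3/2}^2+\gamma_3\n\zeta_2^2\big)\ls\mathcal Z^{3/2}.
\end{equation}

\emph{Step 3: regularity of the beam.} We test with $w=A_\sigma^{-1}L\Lambda^3\theta$. Then $d_\sigma w=0$, $\n w\ls\n\theta_3$ and $\n w_1\ls\n\theta_{7/2}$. We integrate both inertial terms by parts in time. By \eqref{At} and $\n{L\Lambda^3\zeta}_{X'}\ls\n\zeta_{3/2}$,
\[
|(\vp,\pd_t(\sigma w))|\ls\n{\nabla\vp}\big(\n\theta_{7/2}+\n\zeta_{3/2}\big).
\]
The inertia of the beam produces $\vr\n{\Lambda^{3/2}\zeta}^2$, and the damping term is $\ls\n\zeta_{3/2}\n\theta_{7/2}$. With \eqref{tang} and Young's inequality we get
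\[
\int\big(\n\theta_{7/2}^2+\n\Theta_{-1/2}^2\big)\ls\mathcal Z^{3/2}.
\]

\emph{Step 4: the time derivative.} We test with $\vp_t$, which is justified by \eqref{strong} and mollification in time. As $\Theta\in\cT_N$, \eqref{strong} gives
\[
\vr(\vr\zeta_t+\Theta,\zeta_t)=\n{\vr\zeta_t+\Theta}^2+(\mathbb S_{22}|_{z=1},\Theta),
\]
and the last term is $\ls Y_0\n\Theta_{-1/2}$. Differentiating the constraint and using \eqref{two}, we see that the pressure term has modulus $|(\nabla q,\sigma_tz\nabla^\perp\vp_1)|\ls Y_0\n{\nabla\vp}_*$. The viscous term is $\frac12\frac d{dt}a_\sigma(\vp,\vp)-\frac12\int(\frac d{dt}\mathbb C)\nabla\vp:\nabla\vp$. The last integral is linear in $\sigma_t$ and $\sigma_{xt}$. After an integration by parts in $x$ it is
\[
\ls\n{\sigma_t}\big(\n\sigma_2\n{\nabla\vp}_*^2+\n{\nabla\vp}_*\n{\nabla\vp_x}\big)\ls Y_0\n{\nabla\vp}_* .
\]
Altogether,
\[
\sup\n{\nabla\vp}^2+\int\big(\n{\vp_t}^2+\n{\vr\zeta_t+\Theta}^2\big)\ls\mathcal Z^{7/4}.
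\]

\emph{Step 5: pressure and normal derivatives.} We claim that
\[
Y_0\ls M:=\n{\vp_t}+\n g+\n{\nabla\vp}+\n{\nabla\vp_x}.
\]
Note that $\n{\nabla\vp}_*\ls M$. Testing with $A_\sigma^{-1}\cB q$ gives $\n q\ls M$. Differentiating \eqref{fwd} in $x$, we find for $w\in H^1_0$
\[
(q_x,d_\sigma w)=(g-\sigma\vp_t,w_x)+a_\sigma(\vp_x,w)+a'(\vp,w)-(q,\Div(\dot A_{\sigma_x}w)).
\]
The choice $w=A_\sigma^{-1}\cB q_x$ gives $\n{q_x}\ls M+\n q_*$, and so $\n{q_x}\ls M$ by \eqref{aniso}. Let $\mathbf n=(-z\sigma_x,1)$. The momentum equation in \eqref{strong} and $\pd_zd_\sigma\vp=0$ now show that
\[
\big\||\mathbf n|^2\vp_{zz}-\sigma q_z\mathbf n\big\|+\n{\mathbf n\cdot\vp_{zz}}\ls M .
\]
Multiplying the first expression by $\mathbf n$ bounds $q_z$, and then $\vp_{zz}$. This proves the claim.

Steps 1, 2, 4 and 5 give $\mathcal Z^2\ls\mathcal Z^{7/4}$, so $\mathcal Z\ls1$. This is \eqref{dualest} for $\nu=\frac12$. If $\gamma_3>0$, then \eqref{tang} also bounds $\zeta$ in $L^2H^2$. We multiply $\vr\zeta_t+\Theta\in L^2L^2$ by $\Lambda^4\theta$ and integrate by parts in time. This bounds $\theta$ in $L^2H^4$, and hence $\zeta_t$ in $L^2L^2$. \qed

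\section{Appendix: Proof of estimate \eqref{res}}\label{app:res}
We use \eqref{kappa} and \eqref{dualest} throughout. By \eqref{aniso}, any two heights $\sigma_1,\sigma_2$ among $\sigma,\bar\eta,\eta$ satisfy $|(a_{\sigma_1}-a_{\sigma_2})(w,\vp)|\ls\n{\sigma_1-\sigma_2}_1\n{\nabla w}Y$.

\paragraph{$R_1$-term.} Theorem~\ref{thm:Pi} with $j=2$ gives $|R_1|\ls\eps\kappa Y$.

\paragraph{$R_2$-term.} We have $\n{\wt m-\sigma u_h}\le\tau\n{D_tm^k}+\n{(\bar\eta-\sigma)u_h}\ls\eps\kappa$. Further,
\[
(q,d_\sigma u_h)=(q,d_{\bar\eta}u_h)-(\nabla q,\dot A_{\sigma-\bar\eta}u_h)
\]
is $\ls(h+\eps)\kappa Y$. Hence $|R_2|\ls\eps\kappa Y$.

\paragraph{$R_3$-term.} Here $\eta_h-\eta_h^k=(t-t_k)\xi_h$, $\n{\wt\xi-\xi_h}\le\eps\kappa$, and $\xi_h-\xi$ has mean zero. By \eqref{symbol}, Bernstein's inequality in $\cT_N$ and \eqref{param},
\begin{align*}
|R_3|&\ls\eps^2\n{\xi_h}_\nu\big(\n\zeta_{4-\nu}+\n\theta_{6-\nu}\big)+\eps\kappa\n{\zeta_t}+N^{-1}\n s_{1/2}\n{\xi_h-\xi}_{1/2}\\
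&\ls\big(\eps^2N^{3-2\nu}+\eps N^{1-\nu}+N^{-1}\big)\kappa Y\ls\delta\kappa Y .
\end{align*}

\paragraph{$R_4$-term.} Let $p=1/\beta>2$ and $\iota=\n{u_h^k-u_h^{k-1}}+\n{\xi_h^k-D_t\eta_h^{k-1}}$. By \eqref{energy}, $\iota\ls1$ and $\int\iota^2\ls\tau$. Hence $\n\iota_{L^p(0,T)}\ls\delta$. In $c^k(\vp)$ we replace $b^k$ by $b_h$ and $D_t\eta_h^{k-1}$ by $\xi_h$. By the Gagliardo--Nirenberg inequality the change is
\[
\ls\iota\kappa\n\vp_{W^{1,p}}\ls\iota\kappa Y^{1-2/p}.
\]
Its integral is $O(\delta)$ by H\"older's inequality. Now $b_h\cdot\ez=0$ on $\pd\Oh$ and $\Div b_h=d_{\bar\eta}u_h-\xi_h$. After an integration by parts, what remains of $R_4$ is $\frac12(d_{\bar\eta}u_h,u_h\cdot\vp)$. Since $d_{\bar\eta}u_h\perp Q_h^f$, this is
\[
\ls\kappa\inf_{q_h\in Q_h^f}\n{u_h\cdot\vp-q_h}\ls\kappa h^{2/p}\n{u_h\cdot\vp}_{W^{1,p/(p-1)}}\ls\delta\kappa^2\n\vp_1 .
\]
So $\int|R_4|\ls\delta$.

\paragraph{$R_5$-term.} Since $d_\eta u=0$, we have $(q,d_\sigma u)=(\nabla q,\dot A_eu)$. Hence $|R_5|\ls\n e_1\kappa Y$.

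\paragraph{$R_6$-term.} Put $F=\n{e_u}+(\n e_1+\delta)\kappa$. By \eqref{trace} and $e_t=\xi-J_h\xi_h$,
\begin{equation}\label{F}
\n{A_{\bar\eta}u_h-A_\eta u}+\n{\xi_h-\xi}_{-1/2}+\n{e_t}_{-1/2}\ls F .
\end{equation}
Let $w=\cB\Div(\dot A_e\vp)$, so that $r=A_\eta^{-1}w$ and $\n w_1+\n r_1\ls\n e_1Y$. As $\n b_{L^4}\n u_{L^4}\ls\kappa$, the last two terms of $R_6$ are $\ls\n e_1\kappa Y$. By \eqref{At}, so is $\langle(\pd_tA_\eta^{-1})w,\eta u\rangle$.

It remains to treat $w_t$. For $U\in L^2$ let $\pi=\cB^*U$. By \eqref{stokes}, and since $\cB$ commutes with $\pd_x$, we have $\n{\nabla\pi}\ls\n U$ and $\n{\nabla\pi}_X\ls\n U_X$. We use the last form in \eqref{two} when the time derivative falls on $e$, and the middle form when it falls on $\vp$:
\[
(w_t,U)=-(e_tz\nabla^\perp\vp_1,\nabla\pi)-(\dot A_e\vp_t,\nabla\pi).
\]
This shows that $w_t\in L^2L^2$, and hence $r\in\mathcal W$. Now take $U=\eta A_\eta^{-T}u$, for which $\n U\ls1$ and $\n U_X\ls\kappa$. By \eqref{aniso} and \eqref{F}, the two terms are $\ls F(\kappa Y)^{1/2}$ and $\ls\n e_1\kappa Y$, respectively. Therefore $|R_6|\ls F(\kappa Y)^{1/2}+\n e_1\kappa Y$.

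\paragraph{$R_7$-term.} We write
\[
R_7=((b_h\cdot\nabla)\vp,e_u)+\big(((A_{\bar\eta}u_h-A_\eta u)\cdot\nabla)\vp,u\big)-((\xi_h-\xi)z\vp_z,u).
\]
For the first two terms we use $\n{b_h}_{L^4}+\n u_{L^4}\ls\kappa^{1/2}$ and $\n{\nabla\vp}_{L^4}\ls Y^{1/2}$. For the third we use \eqref{aniso}. With \eqref{F} we get $|R_7|\ls F(\kappa Y)^{1/2}$.

\medskip
Finally, $F(\kappa Y)^{1/2}\le\n{e_u}(\kappa Y)^{1/2}+(\n e_1+\delta)\kappa(\kappa+Y)$. H\"older's inequality in time gives \eqref{res}. \qed

\section{Appendix: Proof of Lemma~\ref{lem:gap}}\label{app:gap}
Here we work in the Eulerian variables, and no constant depends on $\min\eta$. Let
\[
S=\int_\Sigma\frac1\eta,\qquad D^2=\int_{\Omega_\eta}|\nabla u|^2+\gamma_3\n{\xi_x}^2,\qquad j=\int_0^\eta u_1\,dy .
\]
The mean $\langle\eta\rangle\ge1/R$ is conserved. The energy inequality gives $\n\eta_2\ls1$, $S\gtrsim1$ and $\int D^2dt\ls1$. From $0<\eta(x+l)\le\eta(x)+l\eta_x(x)+C|l|^{3/2}$ we deduce
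\begin{equation}\label{geo}
|\eta_x|\ls\eta^{1/3},\qquad(\min\eta)^{-1/3}\ls S .
\end{equation}
So it suffices to bound $S$. Incompressibility and Poincar\'e's inequality in $y$ give
\begin{equation}\label{flux}
\xi=-j_x,\qquad\n{\eta^{-3/2}j}+\n{\eta^{-1/2}\xi}\ls D .
\end{equation}

In \cite{GH} the equations are tested with a field of flux $\eta_x$. This produces the term $\n{\xi_x}^2$, which is not controlled if $\gamma_3=0$. We use instead the flux $Q$ defined by
\[
Q+\alpha\eta^3\pd_x^4Q=\eta_x ,
\]
with a small constant $\alpha>0$. After division by $\eta^3$ this is a coercive problem. Locally in time we have $Q\in L^\infty H^4\cap H^1H^2$. With $P=\eta_x-Q$,
\[
H^2:=(\eta_x,\pd_x^4Q)=\n{Q_{xx}}^2+\alpha^{-1}\n{\eta^{-3/2}P}^2 .
\]
In particular $\n{\eta_x}\ls H$. Since $-(\eta_x,Q_{xx})\ge-\n P\n{Q_{xx}}\ge-C\alpha^{1/2}H^2$, for small $\alpha$ we have
\begin{equation}\label{good}
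(B\eta,-Q_x)\ge\tfrac12\gamma_2H^2 .
\end{equation}

\emph{Step 1: bounds for $Q$.} By \eqref{geo}, $\eta^{3/4}$ is uniformly Lipschitz. So $\Sigma$ has a cover of bounded overlap by intervals whose length is comparable to $\eta^{3/4}$ and on which $\eta$ is comparable to a constant. Let $a\in\{0,-\frac34\}$. Interpolation on these intervals gives, for every $\lambda>0$,
\begin{equation}\label{wint}
\n{\eta^{a+3/4}g_x}+\n{\eta^{a+3/8}g}_{L^\infty}\le\lambda\n{\eta^{a+3/2}g_{xx}}+C_\lambda\n{\eta^ag}.
\end{equation}
The function $\eta^{-a-3/2}(\eta^{2a+3}g)_{xx}-\eta^{a+3/2}g_{xx}$ is a combination of $\eta^{a+1/2}\eta_xg_x$, $\eta^{a+1/2}\eta_{xx}g$ and $\eta^{a-1/2}\eta_x^2g$. By \eqref{geo} and \eqref{wint}, its norm is at most $\frac12\n{\eta^{a+3/2}g_{xx}}+C\n{\eta^ag}$. Hence we can fix $\alpha$ so small that
\begin{equation}\label{wcoer}
[g]_a^2:=\n{\eta^ag}^2+\n{\eta^{a+3/2}g_{xx}}^2\ls(g+\alpha\eta^3\pd_x^4g,\eta^{2a}g).
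\end{equation}

Let $Q_0$ be obtained by gluing the means of $\eta_x$ over the intervals with a partition of unity. By Poincar\'e's inequality,
\[
\n{\eta^{-3/4}(\eta_x-Q_0)}+\n{\eta^{-3/8}(\eta_x-Q_0)}_{L^\infty}+\n{\pd_xQ_0}+\n{\eta^{3/4}\pd_x^2Q_0}\ls\n{\eta_{xx}}\ls1 .
\]
For $g=Q-Q_0$ we have $g+\alpha\eta^3\pd_x^4g=\eta_x-Q_0-\alpha\eta^3\pd_x^4Q_0$. Two integrations by parts in \eqref{wcoer} give $[g]_{-3/4}\ls1$. Then \eqref{wint} yields
\begin{equation}\label{Q}
\n{Q_x}\ls1,\qquad|P|\ls\eta^{3/8},\qquad|Q|\ls\eta^{1/3}.
\end{equation}
Next, $Q_t+\alpha\eta^3\pd_x^4Q_t=-j_{xx}-3P\xi/\eta$. So \eqref{wcoer} with $a=0$, together with \eqref{geo}, \eqref{flux} and \eqref{Q}, gives
\begin{equation}\label{Qt}
\n{Q_t}+\n{\eta^{3/2}Q_{txx}}\ls\big(1+(\min\eta)^{-1/8}\big)D\ls S^{1/2}D .
\end{equation}

\emph{Step 2: the test function.} Consider a maximal time interval $I$ on which $\min\eta<\langle\eta\rangle/2$. Outside such intervals, and at their left end points, we have $S\ls1$. On $I$ we have $H\gtrsim\n{\eta_x}\gtrsim1$. Let
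\[
\chi(z)=3z^2-2z^3,\qquad\Psi=Q\chi(y/\eta),\qquad\Phi=(\Psi_y,-\Psi_x).
\]
By Lemma~\ref{lem:test}, $\Phi$ is admissible, with trace $\psi=-Q_x$. By \eqref{geo} and \eqref{Q}, $Q^2/\eta\ls S$. Thus $J=\int_{\Omega_\eta}u\cdot\Phi+\vr(\xi,\psi)$ satisfies $|J|\ls S^{1/2}$. Direct differentiation gives the first inequality in
\begin{equation}\label{rest}
\int_{\Omega_\eta}(\Psi_{xx}^2+\Psi_{xy}^2)\ls\int_\Sigma\Big(Q_{xx}^2+\frac{Q_x^2}\eta+\frac{Q^2\eta_{xx}^2}\eta+\frac{Q^4+P^2}{\eta^3}\Big)\ls SH^2\qquad\text{on }I .
\end{equation}
For the second we use $\n{Q_x}_{L^\infty}\ls H$. The term with $Q^4$ is bounded by applying the Cauchy--Schwarz inequality to
\[
\int\frac{Q^4}{\eta^3}=\int\frac{Q^3(\eta_x-P)}{\eta^3}=\frac32\int\frac{Q^2Q_x}{\eta^2}-\int\frac{Q^3P}{\eta^3}.
\]

\emph{Step 3: the terms of \eqref{weak}.} As $u_1$ vanishes on the boundary and $\chi'''=-12$, the leading viscous term is
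\[
\int_{\Omega_\eta}\pd_yu_1\Psi_{yy}=12\int_\Sigma\frac{j(\eta_x-P)}{\eta^3}=6S'+O(DH).
\]
The leading convective term satisfies $|\int u_1u_2\Psi_{yy}|\ls D^2$, because $|\Psi_{yy}|\ls\eta^{-2}$. Extending $u$ by zero to $y<0$, we have $\n u_{L^4}^2\ls D$ uniformly. So by \eqref{rest} the other viscous and convective terms are $\ls S^{1/2}DH$. The damping term is $\ls DH$.

For the inertia of the beam, \eqref{flux} and \eqref{Qt} give $|(\xi,\psi_t)|=|(j,Q_{txx})|\ls S^{1/2}D^2$. For the inertia of the fluid we integrate by parts, in agreement with the meaning of $\langle\Phi_t,\cdot\rangle$:
\[
\int_{\Omega_\eta}u\cdot\Phi_t=\int_{\Omega_\eta}(\pd_xu_2-\pd_yu_1)\Psi_t+\int_\Sigma\xi\eta_xQ_t .
\]
Since $|\Psi_t|\ls|Q_t|+|\xi|/\eta$, this is $\ls S^{1/2}D^2$ as well. Collecting the terms and using \eqref{good}, we find on $I$
\[
(6S+J)'+\tfrac12\gamma_2H^2\le CS^{1/2}(DH+D^2),\qquad\text{hence}\qquad(6S+J)'\le CSD^2 .
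\]
As $|J|\ls S^{1/2}$ and $\int D^2dt\ls1$, Gr\"onwall's lemma gives $S\ls1$ on $I$. \qed

\end{document}
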